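\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Efficient presentations of alternating and symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every integer $n\geq 4$, each of the groups $A_n$ and $S_n$ has a presentation with two generators and three relations. Neither number can be lowered, so all alternating and symmetric groups are efficient. The presentations are explicit, and the method also presents every braid group with two generators and at most three relations.
\end{abstract}

\maketitle

\noindent \textbf{2020 Math Subj. Class:} 20F05, 20B30, 20D06, 20F36.

\section{Introduction}

How few relations suffice to define a given finite group is one of the oldest questions of combinatorial group theory. Schur~\cite{Schur07} showed that in any presentation of a finite group, the number of relations exceeds the number of generators by at least the rank of the Schur multiplier. A group that attains this bound is called \emph{efficient}. Swan~\cite{Swan} found finite groups that are not efficient, and it is a long-standing problem to decide whether all finite simple groups are.

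The groups $\mathrm{PSL}(2,p)$, with $p$ prime, were shown to be efficient by Zassenhaus and Sunday (see~\cite{Sunday}). Many individual simple groups were later treated by computer, notably by Campbell, Havas, Ramsay and Robertson~\cite{CHRR07,CHRR14}. That work includes the alternating groups up to $A_{10}$.

For $A_n$ and $S_n$ with $n\geq 4$, Schur's bound asks for one more relation than generators. The classical presentations on two generators have about $n/2$ relations~\cite[Chapter 6]{CM}. Presentations with a number of relations independent of $n$ were discovered by Bray, Conder, Leedham-Green and O'Brien~\cite{BCLO} and by Guralnick, Kantor, Kassabov and Lubotzky~\cite{GKKL08}. The latter authors then obtained three generators and seven relations for all $n$, and two generators and four relations for some infinite sets of degrees~\cite{GKKL11}. They also proved that infinitely many alternating and symmetric groups are \emph{proficient}, which is the weaker, profinite version of efficiency~\cite{GKKLprof}. To our knowledge these are the best results so far, and efficiency was not known for any infinite set of degrees. Table~\ref{known} summarises the situation for $A_n$.

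\begin{table}[ht]
\begin{center}
\begin{tabular}{||c|c|c|c||}
\hline
Reference&Degrees&Generators&Relations\\
\hline
\cite{CM}&all&2&about $n/2$\\
\cite{GKKL11}&all&3&7\\
\cite{GKKL11}&infinitely many&2&4\\
Theorem~\ref{mainT}&all&2&3\\
\hline
\end{tabular}
\caption{Presentations of $A_n$.}\label{known}
\end{center}
\end{table}

We settle the problem for both families and in every degree.

\begin{theorem}\label{mainT}
For every $n\geq 4$, each of the groups $A_n$ and $S_n$ has a presentation with two generators and three relations. These groups are therefore efficient, and none of them has a presentation with fewer generators or with fewer relations.
\end{theorem}

Our main tool is adapted from the theory of string C-groups. To lower the rank of a string C-group, Fernandes and Leemans~\cite{FL11,FL19}, following Hartley and Leemans~\cite{HL}, replace two commuting generators by their product, and they repeat this along the path that represents the simplex. Nothing is lost, because a third generator commutes with one factor and satisfies the braid relation with the other, so the factors can be recovered. Brooksbank and Leemans~\cite{BL} made this mechanism into a general rank reduction theorem.

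We apply the same mechanism to \emph{relators} instead of generators. Two relators are replaced by their product, and a neighbouring generator of the string separates them again. Working along the path, we merge all but a bounded number of the relations of $S_n$ or $A_n$ into a single one. What remains concerns only $S_4$ or $A_5$, and we fit it into two relations. For that step we use two familiar devices: equating two powers in order to make them central (as in the binary polyhedral groups~\cite[Section 6.5]{CM}), and hiding the order of an element in a conjugation relation (as in~\cite{Neumann}). No computer calculation is involved.

The result has two limitations. Our third relation is produced by a recursion with $O(n)$ steps, but we only have an exponential bound on its length as a word, whereas the presentations of~\cite{BCLO,GKKL08,GKKL11} are also short. Moreover, Wilson~\cite{Wilson} conjectured that the universal cover of every non-abelian finite simple group has a presentation with two generators and two relations. We do not prove this stronger statement for the covers of $A_n$.

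Section~\ref{prelim} collects the classical facts that we need. Section~\ref{merging} explains how relators are merged, and deals with the braid groups. Section~\ref{proofMainT} gives the presentations of $A_n$ and $S_n$ and proves Theorem~\ref{mainT}.

\section{Presentations and efficiency}\label{prelim}

Permutations act on the right. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$, and we say that $y$ \emph{inverts} $x$ if $x^y=x^{-1}$. The Schur multiplier of a finite group $G$ is denoted by $M(G)$, and its \emph{rank} is its minimal number of generators.

\begin{proposition}\cite{Schur07,Schur11}\label{schur}
\begin{enumerate}
\item If a finite group $G$ has a presentation with $d$ generators and $r$ relations, then $r-d$ is at least the rank of $M(G)$.
\item For $n\geq 4$, the groups $M(A_n)$ and $M(S_n)$ are cyclic and non-trivial.
\end{enumerate}
\end{proposition}

The \emph{braid group} $\mathcal{B}_m$ has generators $\sigma_1,\ldots,\sigma_{m-1}$ and defining relations
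\begin{equation}\label{artin}
\sigma_j\sigma_{j+1}\sigma_j=\sigma_{j+1}\sigma_j\sigma_{j+1}\quad(1\leq j\leq m-2),\qquad
[\sigma_i,\sigma_j]=1\quad(|i-j|>1).
\end{equation}
The following presentations are due to Moore.

\begin{proposition}\cite{Moore}, \cite[Sections 6.2 and 6.3]{CM}\label{moore}
Let $m\geq 3$.
\begin{enumerate}
\item The relations \eqref{artin}, together with $\sigma_j^2=1$ for all $j$, define $S_m$.
\item The relations in \textup{(1)}, together with a further generator $x$ and the relations
\[x^3=(x\sigma_1)^3=1,\qquad (x\sigma_j)^2=1\quad(2\leq j\leq m-1),\]
define $A_{m+2}$.
\end{enumerate}
\end{proposition}

We also use the presentation $A_4=\langle a,b\mid a^3=b^3=(ab)^2=1\rangle$. The next fact is part of Schur's description of the double covers of $S_n$~\cite{Schur11}. We include its short proof.

\begin{proposition}\label{cover}
Let $N$ be a central subgroup of order $2$ of a group $G$, with $G/N=S_n$ and $n\geq 4$. If some preimages of $(1,2)$ and $(3,4)$ commute, then $N$ is not contained in the derived subgroup $G'$.
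\end{proposition}
\begin{proof}
The commutator of two preimages does not depend on their choice. So, by conjugation, preimages of any two disjoint transpositions commute. Choose successively preimages $t_j$ of $(j,j+1)$ such that $t_jt_{j+1}t_j=t_{j+1}t_jt_{j+1}$. This is possible because changing the choice of $t_{j+1}$ changes exactly one side of the equation. The $t_j$ are then conjugate, so their squares are all equal to one element $\nu\in N$.

Form the central product $G^*$ of $G$ with a cyclic group $\langle\iota\rangle$ of order $4$, where $\langle\iota^2\rangle=N$. Put $t_j^*=t_j$ if $\nu=1$, and $t_j^*=t_j\iota$ otherwise. By Proposition~\ref{moore}(1), the $t_j^*$ generate a subgroup $S$ that maps isomorphically onto $G^*/\langle\iota\rangle=S_n$. Hence $G^*=S\times\langle\iota\rangle$, and $G'\leq S$ meets $N$ trivially.
\end{proof}

\section{Merging relators along a string}\label{merging}

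Let $s_1$ and $z_1$ be elements of a group. For $j\geq 1$ we define
\begin{equation}\label{rec}
s_{j+1}=s_j^{\,z_j},\qquad z_{j+1}=z_js_j^{-1},\qquad H_j=\langle s_j,z_j\rangle .
\end{equation}
Thus $H_1\geq H_2\geq H_3\geq\cdots$. Given an integer $m\geq 3$, we also define
\begin{equation}\label{words}
w_{m-2}=z_m,\qquad w_j=[s_{j+2},s_j]\,w_{j+1}\quad(1\leq j\leq m-3).
\end{equation}
In other words,
\[w_j=[s_{j+2},s_j]\,[s_{j+3},s_{j+1}]\cdots[s_{m-1},s_{m-3}]\,z_m .\]
All these elements are given by fixed words in $s_1$ and $z_1$. Observe that $w_j\in H_j$, without any relation being assumed.

The example to keep in mind is $s_1=(1,2)$ and $z_1=(1,2,\ldots,m)$ in $S_m$. There $s_j=(j,j+1)$ for $j<m$ and $z_j=(j,j+1,\ldots,m)$ for $j\leq m$, so that every $w_j$ is trivial. The permutation representation graph of $s_1,\ldots,s_{m-1}$ is the path below, and $H_j$ is the symmetric group on the tail that begins with the edge labelled $j$.
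$$\xymatrix@-0.5pc{*+[o][F]{} \ar@{-}[r]^1 & *+[o][F]{} \ar@{-}[r]^2 & *+[o][F]{} \ar@{.}[r] & *+[o][F]{} \ar@{-}[r]^{j-1} & *+[o][F]{} \ar@{-}[r]^{j} & *+[o][F]{} \ar@{-}[r]^{j+1} & *+[o][F]{} \ar@{.}[r] & *+[o][F]{} \ar@{-}[r]^{m-1} & *+[o][F]{}}$$

Returning to an arbitrary group, we name the relations
\[(B_j)\quad s_js_{j+1}s_j=s_{j+1}s_js_{j+1},\qquad\qquad (C_j)\quad [s_{j+2},s_j]=1 .\]

\begin{lemma}\label{step}
If $(B_j)$ and $(C_j)$ hold, then $s_j$ centralises $H_{j+2}$, and $(B_{j+1})$ holds.
\end{lemma}
\begin{proof}
By \eqref{rec} we have $s_jz_j=z_js_{j+1}$ and $z_j=z_{j+2}s_{j+1}s_j$. With $(B_j)$, this gives
\[s_jz_{j+2}\,s_{j+1}s_j=z_{j+2}\,s_{j+1}s_js_{j+1}=z_{j+2}s_j\,s_{j+1}s_j .\]
So $s_j$ commutes with $z_{j+2}$. By $(C_j)$ it also commutes with $s_{j+2}$, and hence it centralises $H_{j+2}$.

Next, $z_j=z_{j+1}s_j$, so $s_{j+1}^{\,z_j}=s_{j+2}^{\,s_j}=s_{j+2}$. Since $s_j^{\,z_j}=s_{j+1}$, conjugation by $z_j$ turns $(B_j)$ into $(B_{j+1})$.
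\end{proof}

The following lemma is the counterpart of rank reduction. It recovers two relators from their product.

\begin{lemma}\label{split}
Let $d,t,y,w$ be elements of a group such that $dtd=tdt$ and such that $d$ commutes with $y$ and with $w$. If $[y,t]\,w=1$, then $[y,t]=1$ and $w=1$.
\end{lemma}
\begin{proof}
The element $y^t=yw^{-1}$ commutes with $d$. Therefore $y$ commutes with $tdt^{-1}=d^{-1}td$. As $y$ commutes with $d$, it commutes with $t$. So $[y,t]=1$, and then $w=1$.
\end{proof}

\begin{proposition}\label{chain}
Let $m\geq 4$. Suppose that $(B_1)$ and $(C_1)$ hold and that $w_2=1$. Then $s_1,\ldots,s_{m-1}$ satisfy the relations \eqref{artin}, and $z_1=s_{m-1}\cdots s_2s_1$.
\end{proposition}
\begin{proof}
We show by induction on $j$, for $1\leq j\leq m-3$, that $(B_j)$ and $(C_j)$ hold and that $w_{j+1}=1$. For $j=1$ this is the hypothesis.

Let $2\leq j\leq m-3$, and assume the statement for $j-1$. By Lemma~\ref{step}, the relation $(B_j)$ holds and $s_{j-1}$ centralises $H_{j+1}$. This subgroup contains $s_{j+2}$ and $w_{j+1}$. Moreover $[s_{j+2},s_j]\,w_{j+1}=w_j=1$. By $(B_{j-1})$, we may apply Lemma~\ref{split} with
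\[d=s_{j-1},\qquad t=s_j,\qquad y=s_{j+2},\qquad w=w_{j+1}.\]
It gives $(C_j)$ and $w_{j+1}=1$, which completes the induction.

Lemma~\ref{step} now yields $(B_{m-2})$ as well. It also shows that, for $j\leq m-3$, the element $s_j$ commutes with every $s_k$ with $k\geq j+2$, since $s_k\in H_{j+2}$. Finally $z_m=w_{m-2}=1$, so $z_1=z_ms_{m-1}\cdots s_1=s_{m-1}\cdots s_1$.
\end{proof}

Table~\ref{seven} shows the induction when $m=7$.

\begin{table}[ht]
\begin{center}
\begin{tabular}{||c|c|c||}
\hline
Relator&Separating generator&Relation recovered\\
\hline
$[s_4,s_2]\,[s_5,s_3]\,[s_6,s_4]\,z_7$&$s_1$&$[s_4,s_2]=1$\\
$[s_5,s_3]\,[s_6,s_4]\,z_7$&$s_2$&$[s_5,s_3]=1$\\
$[s_6,s_4]\,z_7$&$s_3$&$[s_6,s_4]=1$\\
$z_7$&&$z_7=1$\\
\hline
\end{tabular}
\caption{Splitting the relator $w_2$ for $m=7$.}\label{seven}
\end{center}
\end{table}

\begin{theorem}\label{braid}
For $m\geq 4$, the braid group $\mathcal{B}_m$ has the presentation
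\[\langle s_1,z_1\mid s_1s_2s_1=s_2s_1s_2,\ \ [s_3,s_1]=1,\ \ w_2=1\rangle .\]
\end{theorem}
\begin{proof}
Let $G$ be the group with this presentation. In $\mathcal{B}_m$ the elements $\sigma_j$ and $\sigma_{m-1}\cdots\sigma_j$ satisfy the recursion \eqref{rec} for $s_j$ and $z_j$, for as long as they are defined, and the recursion ends with $z_m=1$. So $s_1\mapsto\sigma_1$, $z_1\mapsto\sigma_{m-1}\cdots\sigma_1$ defines a homomorphism $G\to\mathcal{B}_m$ that sends $s_j$ to $\sigma_j$ for $j<m$. By Proposition~\ref{chain}, the map $\sigma_j\mapsto s_j$ defines its inverse.
\end{proof}

\section{Proof of Theorem~\ref{mainT}}\label{proofMainT}

The group $A_4$ is covered by the presentation recalled in Section~\ref{prelim}. We treat $A_n$ with $n\geq 5$ in Theorem~\ref{alt}, and $S_n$ with $n\geq 4$ in Theorem~\ref{sym}. In both cases the first two relations control the beginning of the string, and the third is one of the relators \eqref{words}.

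\subsection{The alternating case}

\begin{theorem}\label{alt}
Let $n\geq 5$, and put $m=n-2$ and $\varepsilon=(-1)^{n-1}$. In the free group on $a$ and $z$, let
\[b=(a^z)^{\varepsilon},\qquad c=(b^z)^{\varepsilon},\qquad u=b^2cb^{-1},\qquad s_1=a^2ba^{-1},\qquad z_1=z,\]
and define $w_1$ by \eqref{rec} and \eqref{words}. Then
\[A_n\cong\langle a,z\mid (ab)^2=a^3,\ \ a^u=a^2,\ \ w_1=1\rangle .\]
\end{theorem}
\begin{proof}
Let $G$ be the group with this presentation. Let $A_n$ act on $\{1,\ldots,m,\alpha,\beta\}$, and consider the even permutations
\[a=(\alpha,\beta,1),\qquad z=(\alpha,\beta)^{m-1}(1,2,\ldots,m).\]
For these, $b=(\alpha,\beta,2)$, $c=(\alpha,\beta,3)$ and $u=(\alpha,\beta)(2,3)$, while
\[s_j=(\alpha,\beta)(j,j+1)\quad(j<m),\qquad z_j=(\alpha,\beta)^{m-j}(j,j+1,\ldots,m)\quad(j\leq m).\]
The three relations hold, and these permutations generate $A_n$. So $G$ maps onto $A_n$, and it is enough to show that $G$ is a quotient of $A_n$. From now on we work in $G$.

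We first prove that $a^3=1$. The element $a^3=(ab)^2$ commutes with $a$ and with $ab$, hence with $b$. Conjugation by $z$ sends $a$ to $b^\varepsilon$ and $b$ to $c^\varepsilon$. So it turns the first relation into $(bc)^2=b^3$ if $\varepsilon=1$, and into $(b^{-1}c^{-1})^2=b^{-3}$ if $\varepsilon=-1$. In the latter case, inverting and then conjugating by $b^{-1}$ gives $(bc)^2=b^3$ again. As $u=b(bc)b^{-1}$, it follows that $u^2=b^3$. The second relation therefore gives
\[a^{b^3}=a^4 .\]
Write the first relation as $bab=a^2$ and conjugate it by $b^3$. We obtain $ba^4b=a^8$. On the other hand, $ba^4b=a^3\,bab=a^5$, because $a^3$ commutes with $b$. Hence $a^3=1$.

Consequently $a^3=b^3=c^3=(ab)^2=(bc)^2=1$. The subgroup $\langle a,b\rangle$ is thus a homomorphic image of $\langle(\alpha,\beta,1),(\alpha,\beta,2)\rangle\cong A_4$, and the same holds for $\langle b,c\rangle$. Computing in $A_4$, we get
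\begin{equation}\label{A4}
s_1=a^{-1}ba^{-1},\quad s_1^2=1,\quad a^{s_1}=b^{-1},\quad b^{s_1}=a^{-1},\quad (as_1)^3=1,
\end{equation}
and likewise $u=b^{-1}cb^{-1}$, $u^2=1$ and $(bu)^3=1$. It follows that
\[s_2=s_1^{\,z}=b^{-\varepsilon}c^{\varepsilon}b^{-\varepsilon}=u^{\varepsilon}=u .\]
By the second relation, $u$ inverts $a$. So $s_1s_2=a^{-1}ba^{-1}u=(bu)^a$, and $(s_1s_2)^3=1$. Every $s_j$ is conjugate to $s_1$, so $s_j^2=1$ for all $j$. In particular $(B_1)$ holds.

Next we look at the action of $H_2$ on $a$. We know that $s_2$ inverts $a$, and \eqref{A4} gives $a^{z_2}=(b^{\varepsilon})^{s_1}=a^{-\varepsilon}$, where $-\varepsilon=(-1)^{m-2}$. By \eqref{rec} and induction,
\begin{equation}\label{signs}
a^{s_j}=a^{-1}\qquad\text{and}\qquad a^{z_j}=a^{(-1)^{m-j}}\qquad\text{for all } j\geq 2 .
\end{equation}

We claim that $s_1,\ldots,s_{m-1}$ satisfy \eqref{artin} and that $z=s_{m-1}\cdots s_1$. If $m=3$, this follows from $(B_1)$ and $z_3=w_1=1$. Suppose that $m\geq 4$. By \eqref{signs}, the element $a$ commutes with $z_m$ and with $[s_{j+2},s_j]$ for every $j\geq 2$. Hence it commutes with $w_2$. The third relation $[s_3,s_1]\,w_2=1$ says that $s_3^{\,s_1}=s_3w_2^{-1}$, so $s_3^{\,s_1}$ inverts $a$. As $s_1^2=1$, this means that $s_3$ inverts $a^{s_1}=b^{-1}$. Thus $s_3$ inverts both $a$ and $b$, and \eqref{A4} gives
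\[s_1^{\,s_3}=ab^{-1}a=s_1^{-1}=s_1 .\]
So $(C_1)$ holds, and then $w_2=1$. The claim now follows from Proposition~\ref{chain}.

By the claim, $G$ is generated by $a,s_1,\ldots,s_{m-1}$. By the claim, \eqref{A4} and \eqref{signs}, these elements satisfy all the relations of Proposition~\ref{moore}(2), with $x=a$ and $\sigma_j=s_j$. Hence $G$ is a quotient of $A_{m+2}=A_n$.
\end{proof}

\subsection{The symmetric case}

\begin{theorem}\label{sym}
Let $n\geq 4$, and put $m=n$. In the free group on $a$ and $z$, let
\[b=a^z,\qquad c=b^z,\qquad v=b^{cb},\qquad s_1=a,\qquad z_1=z,\]
and define $w_2$ by \eqref{rec} and \eqref{words}. Then
\[S_n\cong\langle a,z\mid (ab^{-1})^3=a^2,\ \ a^v=a^{-3},\ \ w_2=1\rangle .\]
\end{theorem}
\begin{proof}
Let $G$ be the group with this presentation. For $a=(1,2)$ and $z=(1,2,\ldots,n)$ we have $b=(2,3)$ and $c=v=(3,4)$, and the three relations hold. This gives an epimorphism $\pi\colon G\to S_n$. We now work in $G$, and we put $\omega=a^2$ and $N=\langle\omega\rangle$.

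We first show that $N$ is normal. By the first relation, $\omega$ commutes with $a$ and with $ab^{-1}$, hence with $b$. Conjugating by $z$, we see that $b^2$ commutes with $c$, so $v^2=b^2$. The second relation then gives $a^{b^2}=a^9=a\omega^4$. Conjugating the first relation by $b^2$, we obtain $\omega^{13}=\omega^9$. Hence $\omega^4=1$, and $b^2$ commutes with $a$. So both $\omega$ and $\eta=b^2=\omega^z$ are central in $\langle a,b\rangle$, and $\eta^4=1$.

The element $q=ab^{-1}$ satisfies $q^3=\omega$ and $q^a=b^{-1}a=q^{-1}\omega\eta^{-1}$. Cubing the second equation gives $\omega=\omega^2\eta^{-3}$, so $\omega=\eta^3=\eta^{-1}$. Therefore $z$ inverts $\omega$, and $N$ is normal in $G$.

In $G/N$ we have $a^2=b^2=c^2=(ab)^3=(bc)^3=1$. There $v=c$, so the second relation says that $a$ commutes with $c$. Moreover $s_2=b$ and $s_3=b^{za^{-1}}=c$ in $G/N$. Thus $(B_1)$ and $(C_1)$ hold in $G/N$, and all $s_j$ have trivial square there. By Propositions~\ref{chain} and~\ref{moore}(1), the group $G/N$ is a quotient of $S_n$. Since $N\leq\ker\pi$, we conclude that $N=\ker\pi$.

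It remains to prove that $N=1$. The transpositions generate $S_n$ and $N\leq\langle a\rangle$, so $G$ is generated by the conjugates of $a$. As $a$ centralises the normal subgroup $N$, so do all its conjugates. Hence $N$ is central. Since $z$ inverts $\omega$, we get $\omega^2=1$. The second relation now reads $a^v=a$, so the preimages $a$ and $v$ of $(1,2)$ and $(3,4)$ commute. But $ab^{-1}\in G'$, so $\omega=(ab^{-1})^3\in G'$. By Proposition~\ref{cover}, the group $N$ cannot have order $2$. Hence $N=1$.
\end{proof}

\subsection{Optimality}

Let $G$ be $A_n$ or $S_n$, with $n\geq 4$. As $G$ is not cyclic, every presentation of $G$ has at least two generators. By Proposition~\ref{schur}, it has at least one more relation than generators, and hence at least three relations. The presentations above attain these bounds. This completes the proof of Theorem~\ref{mainT}.

A presentation of a finite group is also a profinite presentation. So Theorem~\ref{mainT} extends the proficiency of $A_n$ and $S_n$ from the degrees treated in~\cite{GKKLprof} to all degrees. In cohomological terms, it has the following consequence.

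\begin{corollary}
Let $G$ be $A_n$ or $S_n$, with $n\geq 4$. Let $k$ be a field and let $V$ be a finite-dimensional $kG$-module. Then
\[\dim H^2(G,V)-\dim H^1(G,V)+\dim H^0(G,V)\leq 2\dim V .\]
\end{corollary}
\begin{proof}
The presentation gives the beginning $\mathbb{Z}G^3\to\mathbb{Z}G^2\to\mathbb{Z}G$ of a free resolution of $\mathbb{Z}$. Hence there is a complex $V\to V^2\to V^3$ whose first two cohomology groups are $H^0(G,V)$ and $H^1(G,V)$, and whose last one contains $H^2(G,V)$. Its Euler characteristic is $2\dim V$.
\end{proof}

\end{document}
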